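\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\pv}{\operatorname{pv}\!\!}
\newcommand{\cK}{{\cal K}}
\newcommand{\rJ}{{\rm J}}
\newcommand{\rK}{{\rm K}}

\begin{document}
\noindent
{\bf LARGE GAP ASYMPTOTICS ON SEVERAL INTERVALS IN ORTHOGONAL,\\
UNITARY AND SYMPLECTIC MATRIX ENSEMBLES}

\begin{quote}\small
For one interval, the gap probabilities of the three symmetry classes are built from
a single pair of $\tau$-functions. For $m$ intervals in the bulk we replace this pair
by the unitary $\tau$-function together with a matrix in ${\rm O}(m,m)$, and use the
resulting formulas to solve the large gap problem. For every $m$ and for
$\beta=1,2,4$ we obtain the asymptotic form of the gap probability, including its
theta function oscillations and its multiplicative constant. Such a formula was
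previously available for $m\le2$ in the unitary case, and for $m=1$ in the
orthogonal and symplectic cases.
\end{quote}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}
Dyson's circular ensembles consist of $N$ points $x_j\in(-L/2,L/2)$ with joint
density proportional to
\begin{equation}\label{pdf}
\prod_{1\le j<k\le N}\big|e^{2\pi ix_k/L}-e^{2\pi ix_j/L}\big|^\beta ,
\end{equation}
where $\beta=1,2,4$ label orthogonal, unitary and symplectic symmetry. Fix
$a_1<\dots<a_{2m}$, put $J_k=(a_{2k-1},a_{2k})$ and $J=J_1\cup\dots\cup J_m$, and let
$E_\beta^{(N)}(J)$ be the probability that $J$ contains no point. The bulk gap
probability is
\[
E_\beta(J;s)=\lim_{N\to\infty}E_\beta^{(N)}(J),\qquad L=\pi N/s .
\]
The density is $s/\pi$, so increasing $s$ amounts to dilating $J$. The Gaussian
ensembles give the same limits \cite{Fo10}.

The large gap problem asks for the behaviour of $E_\beta(J;s)$ as $s\to\infty$. For
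one interval the answer is
\begin{equation}\label{one}
E_\beta((-1,1);s)\sim C_\beta\,s^{(\kappa-1)/4}e^{-\beta s^2/4+(\beta/2-1)s},
\qquad \kappa=\frac\beta2+\frac2\beta-2,
\end{equation}
with
\begin{equation}\label{const}
C_1=2^{7/24}e^{3\zeta'(-1)/2},\qquad C_2=2^{1/12}e^{3\zeta'(-1)},\qquad
C_4=2^{-4/3}e^{3\zeta'(-1)/2}.
\end{equation}
This was predicted by Dyson \cite{Dy76}. The constant was proved for $\beta=2$ by
Krasovsky \cite{Kr04} and Ehrhardt \cite{Eh06}, and for $\beta=1,4$ by Ehrhardt
\cite{Eh07}.

For several intervals $E_2$ is the $\tau$-function of Jimbo, Miwa, M\^ori and Sato
\cite{JMMS80}. Widom \cite{Wi95} found the leading term of its logarithm, and Deift,
Its and Zhou \cite{DIZ97} showed that it oscillates like a Riemann theta function.
The constant was left undetermined there. Fahs and Krasovsky \cite{FK24} found it
for $m=2$. To our knowledge it has remained open for $m\ge3$, and for $\beta=1,4$
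no analogue of (\ref{one}) has been obtained for any $m\ge2$. Theta functions with a
$\beta$-dependent period matrix are familiar from ensembles whose support has gaps
of macroscopic size \cite{BDE00,Sh13,BG24}; see also \cite{CFWW} for the constant at
$\beta=2$ and \cite{BB24} for $\beta=1,4$. Those results do not cover $E_\beta(J;s)$,
in which $N\to\infty$ is taken first.

We start from the structure brought out by Forrester and Witte \cite{FW02}. For one
interval there are two $\tau$-functions $\tau^\pm$, governed by the same equation,
such that
\begin{equation}\label{FW}
E_1(J;s)=\tau^+,\qquad E_2(J;s)=\tau^+\tau^-,\qquad
E_4(J;s/2)=\tfrac12(\tau^++\tau^-).
\end{equation}
(For later occurrences of this factorization see \cite{BS18,ILTZ}.) We regard
$(\tau^+/\tau^-)^{\pm1}$ as the eigenvalues of a matrix in ${\rm O}(1,1)$. For $m$
intervals it becomes a matrix $T\in{\rm O}(m,m)$. In a suitable basis $m$ rows of
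$T$ decay exponentially and determine $E_1$, while $m$ rows grow and determine the
asymptotics of $E_4$.

Some notation is needed to state the outcome. Let $p(z)=\prod_{n=1}^{2m}(z-a_n)$, and
let $\sqrt p\sim z^m$ be analytic off $\bar J$. Subscripts $\pm$ denote boundary
values from above and below. The conditions $\int_{J_k}q\,|p|^{-1/2}dx=0$,
$1\le k\le m$, determine a monic polynomial $q(z)=\prod_{k=1}^m(z-c_k)$, with
$c_k\in J_k$. They also make $q/\sqrt p$ the derivative of a function $g$ analytic
off $\bar J$. We normalize $g$, and define $G$, $h$ and $\Omega$, by
\[
g(z)=z-\frac Gz+O(z^{-2}),\qquad h=\sum_{k=1}^mh_k,\quad h_k={\rm Im}\,g_+(c_k),\qquad
\Omega_j=\frac1\pi\int_{a_{2j}}^{a_{2j+1}}g'\,dx\quad(j<m).
\]
Let $v=(v_1,\dots,v_{m-1})$ be the holomorphic differentials on the Riemann surface
of $\sqrt p$ with $2\int_{J_k}v_{j,+}=\delta_{j,k}-\delta_{j+1,k}$, and put
\[
B_{jl}=2\int_{a_{2l}}^{a_{2l+1}}v_j,\qquad
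U=\sum_{k=1}^m\int_{a_{2k}}^{c_k}v_+,\qquad
Q=\prod_{n=1}^{2m}|q(a_n)|\prod_{\substack{n<l\\ l-n\ {\rm even}}}(a_l-a_n)^{-2}.
\]
The vectors $\Omega$ and $U$ are real. The period matrix $B$ is $i$ times a real
positive definite matrix, so by Poisson summation
\[
\theta(\xi|B)=\sum_{{\bf k}\in\mathbb Z^{m-1}}
e^{\pi i{\bf k}\cdot B{\bf k}+2\pi i{\bf k}\cdot\xi}
\]
has a positive lower bound for real $\xi$. We write $\theta(\xi)=\theta(\xi|B)$, with
$\theta=1$ if $m=1$. Our result is the following.

\medskip\noindent
{\it For every $m\ge1$, every $a_1<\dots<a_{2m}$ and $\beta=1,2,4$, as $s\to\infty$,
\begin{multline}\label{main}
E_\beta(J;s)=C_\beta^m\,
\frac{\big(s^{m/4}Q^{1/8}\theta(0)\big)^{\kappa-1}}{\theta(U)^\kappa}\,
\exp\Big(-\frac\beta2Gs^2+\Big(\frac\beta2-1\Big)hs\Big)\\
\times\theta\Big(s\Omega+\Big(\frac2\beta-1\Big)U\,\Big|\,\frac2\beta B\Big)
\Big(1+O\Big(\frac{\log^2s}s\Big)\Big),
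\end{multline}
with $\kappa$ and $C_\beta$ as in (\ref{one}) and (\ref{const}).}

\medskip
For $\beta=2$, $m=2$ this is the formula of \cite{FK24}. The only known case used in
the proof is $\beta=2$, $m=1$. Sections 2, 3 and 4 treat $\beta=2$, $1$ and $4$.
Throughout, $\Sigma$ is the complement of $J$, $\epsilon_n=(-1)^n$,
$\sigma_3={\rm diag}(1,-1)$, and $[n]=\lceil n/2\rceil$ is the label of the gap with
end-point $a_n$.

\section{Unitary matrix ensembles}
\subsection{A deformed weight}
We connect $E_2$ to a determinant which can be evaluated exactly. Its weight has
exponents $\pm\frac12$ at the end-points, like Akhiezer's weight for orthogonal
polynomials on several intervals \cite{Ak60,CI08}. Half-integer exponents also enter
the one-interval argument of \cite{Eh06}, and differentiation with respect to such an
exponent is a device from \cite{Kr07}.

Let $K$ be the projection on $L^2(\mathbb R)$ with kernel $\sin s(x-x')/\pi(x-x')$,
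so that $E_2(J;s)=\det(1-K\chi_JK)$. Put
\[
\gamma(z)=\prod_{k=1}^m\Big(\frac{z-a_{2k}}{z-a_{2k-1}}\Big)^{1/4},
\]
analytic off $\bar J$ with $\gamma(\infty)=1$. On $J$ we have
$\gamma_\pm=e^{\pm\pi i/4}|\gamma|$. For $-\frac12\le\alpha\le\frac12$ set
\[
w=\gamma^{4\alpha}\chi_\Sigma,\qquad A=1+K(w-1)K .
\]
The function $w-1$ is locally integrable and equals ${\rm const}/x+O(x^{-2})$ at
infinity. The trace norm of $KfK$ is at most $(s/\pi)\|f\|_1$, and its
Hilbert--Schmidt norm is at most $(s/\pi)^{1/2}\|f\|_2$. Hence $A-1$ is
Hilbert--Schmidt. The range of $K$ consists of entire functions, so $A$ is positive
definite and therefore invertible.

Define $A_L$ by replacing $w$ by $1$ outside $[-L,L]$. As $L\to\infty$,
$A_L-A\to0$ in Hilbert--Schmidt norm and ${\rm Tr}(A_L-1)$ converges. It follows that
$\Delta(\alpha,s)=\lim\det A_L$ exists and is positive, and that
\begin{equation}\label{ends}
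\Delta(0,s)=E_2(J;s),\qquad \lim_{s\to0}\Delta(\alpha,s)=1 .
\end{equation}
Let $\cK(x,x')$ be the kernel of $A^{-1}K$, and put
\[
\phi=\phi^0-A^{-1}K(w-1)\phi^0,\qquad \phi^0(x)=(e^{-isx},e^{isx})^t .
\]
The vector $\phi$ is entire, and $\phi,\phi'$ are bounded on $\mathbb R$. With
principal values taken at infinity,
\begin{gather}
\cK(x,x')=\frac{\det(\phi(x'),\phi(x))}{2\pi i(x-x')},\label{CD}\\
\partial_\alpha\log\Delta=4\pv\int_\Sigma w\,\cK(x,x)\log\gamma\,dx,\qquad
\partial_s\log\Delta=\frac1{2\pi}\pv\int(w-1)(e^{isx}\phi_1+e^{-isx}\phi_2)\,dx .
\label{var}
\end{gather}
For $A_L$, (\ref{CD}) is the resolvent formula for integrable kernels \cite{IIKS90},
and (\ref{var}) is the formula for the derivative of a Fredholm determinant. The
norm bounds above, applied also to $\partial_\alpha w$, allow the limit $L\to\infty$
locally uniformly in $\alpha$ and $s$.

We next pass to a Riemann--Hilbert problem. For $\pm{\rm Im}\,z>0$ put
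\begin{gather*}
M(z)=1+\frac1{2\pi i}\int\frac{(w(x)-1)\,\phi(x)\,(-e^{isx},e^{-isx})}{x-z}\,dx,\qquad
Y=Me^{-isz\sigma_3}Z_\pm^{-1},\\
Z_+=\begin{pmatrix}1&0\\-1&1\end{pmatrix},\qquad
Z_-=\begin{pmatrix}0&1\\-1&1\end{pmatrix}.
\end{gather*}
The numerator of the integrand and its derivative are $O(1/|x|)$, so $M\to1$ uniformly
at infinity. The equation $\phi+K(w-1)\phi=\phi^0$ says that the first column of $Y$
is $\phi$. The second column, which we call $\eta$, satisfies $\eta_+-\eta_-=w\phi$.
Near $a_n$ it is $O(|z-a_n|^{\min(0,\epsilon_n\alpha)}\,|\log|z-a_n||)$. Now define
\begin{equation}\label{S}
S=e^{\pi i\alpha\sigma_3/2}\,Y\gamma^{2\alpha\sigma_3}Z_\pm\,e^{-\pi i\alpha\sigma_3/2}.
\end{equation}
Multiplying out shows that $S$ has no jump on $\Sigma$, that it is
$O(|z-a_n|^{-1/3})$ at the end-points, and that
\begin{equation}\label{RH}
S_+=S_-\begin{pmatrix}2\cos\pi\alpha&-1\\1&0\end{pmatrix}\ \ {\rm on}\ J,\qquad
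Se^{isz\sigma_3}=1+\frac{S_1}z+O(z^{-2}).
\end{equation}
In particular $\det S=\det Y=1$. The behaviour at infinity holds because, up to the
constant conjugation in (\ref{S}), $Se^{isz\sigma_3}$ is $M$ times a triangular
matrix with diagonal $\gamma^{\pm2\alpha\sigma_3}$ and off-diagonal entry
$(\gamma^{2\alpha}-\gamma^{-2\alpha})e^{\pm2isz}$.

Average $z(M_{11}-M_{22})$ over $z=\pm ir$ and let $r\to\infty$. The integral for $M$
and (\ref{var}) give the limit $-i\partial_s\log\Delta$. The contributions of
$\gamma^{\pm2\alpha\sigma_3}$ cancel in the average, and so
\begin{equation}\label{ds}
\partial_s\log\Delta=i\,{\rm Tr}(\sigma_3S_1).
\end{equation}

\subsection{Evaluation in terms of theta functions}
On $\Sigma$ we have $g'>0$, and on $J_k$ we have $g_++g_-=2\omega_k$ with $\omega_k$ a
real constant. Thus $g$ is the Schwarz--Christoffel map of the upper half plane onto
that half plane with the slits $[\omega_k,\omega_k+ih_k]$ removed. Translating $J$
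changes nothing in (\ref{main}), so we assume $\omega_1=0$.

Let ${\bf e}_j$ be the unit vectors of $\mathbb R^{m-1}$, with
${\bf e}_0={\bf e}_m=0$, and let $d_k={\bf e}_1+\dots+{\bf e}_{k-1}$. Then
$\omega_k=\pi d_k\cdot\Omega$. Put $u(z)=\int_{a_1}^zv$ off $[a_1,a_{2m}]$, where at
real points $u$ means $u_+$. On $\Sigma$ the jump of $u$ is an integer vector. Also
\begin{equation}\label{half}
u_++u_-=Bd_k\ \ {\rm on}\ J_k,\qquad
u(a_{2k-1})=\tfrac12{\bf e}_{k-1}+\tfrac12Bd_k,\qquad
u(a_{2k})=\tfrac12{\bf e}_k+\tfrac12Bd_k .
\end{equation}
The half periods $u(a_{2k-1})$, $k\ge2$, are odd, so these $m-1$ points are the zeros
of $\theta(u(z))$. The vector of Riemann constants is therefore
$\sum_ku(a_{2k-1})=\sum_ku(a_{2k})$. For an $m$-element subset $I$ of
$\{1,\dots,2m\}$ write
\[
\xi_I=\sum_{n\in I}u(a_n)-\sum_ku(a_{2k})=\tfrac12\delta_I'+\tfrac12B\delta_I,\qquad
\gamma_I(z)=\prod_{n\in I}(z-a_n)^{1/4}\prod_{n\notin I}(z-a_n)^{-1/4},
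\]
where $\delta_I,\delta'_I$ are integer vectors. The set of even indices gives
$\xi_I=0$ and $\gamma_I=\gamma$.

We quote two formulas from Fay \cite[Ch.~I and Cor.~2.19]{Fa73}, in which
${\cal E}(z,z')\sim z-z'$ is the prime form. The first evaluates the Szeg\H o kernel
of a hyperelliptic curve. It states that $\theta(\xi_I)\ne0$ and
\begin{equation}\label{F1}
e^{\pi i\delta_I\cdot(u(z)-u(z'))}
\frac{\theta(\xi_I+u(z)-u(z'))}{\theta(\xi_I)\,{\cal E}(z,z')}
=\frac1{2(z-z')}\Big(\frac{\gamma_I(z)}{\gamma_I(z')}+\frac{\gamma_I(z')}{\gamma_I(z)}\Big)
\end{equation}
in the upper half plane, and by continuation on the whole surface. The second is
\begin{equation}\label{F2}
\det\Big[\frac{\theta(\xi+u(z_k)-u(z_j'))}{\theta(\xi)\,{\cal E}(z_k,z_j')}\Big]_{j,k=1}^m
=c\;\frac{\theta\big(\xi+\sum_ku(z_k)-\sum_ju(z_j')\big)}{\theta(\xi)},
\end{equation}
where $c$ does not depend on $\xi$.

As in \cite{DIZ97,Ko04}, these kernels solve the problem with off-diagonal jumps. Put
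\[
\Theta_\xi({\bf x})=\frac{\theta(\xi+{\bf x})\,\theta(0)}{\theta(\xi)\,\theta({\bf x})},
\]
and with $\Theta=\Theta_{s\Omega}$ and $r=\gamma(z)/\gamma(z')$ define
\begin{equation}\label{N}
{\cal N}(z',z)=\frac12\begin{pmatrix}
(r+r^{-1})\,\Theta(u(z')-u(z))&i(r-r^{-1})\,\Theta(u(z')+u(z))\\
-i(r-r^{-1})\,\Theta(-u(z')-u(z))&(r+r^{-1})\,\Theta(u(z)-u(z'))\end{pmatrix}.
\end{equation}
By (\ref{F1}) the zeros of the theta functions in the denominators cancel. So as a
function of $z$ this matrix is analytic off $\bar J$, including at infinity. It is
$O(|z-a_n|^{-1/4})$ at the end-points and equals $1$ at $z=z'$. From (\ref{half}) and
$\Theta({\bf x}+Bd_k)=e^{-2is\omega_k}\Theta({\bf x})$,
\[
{\cal N}_+={\cal N}_-\begin{pmatrix}0&-e^{-2is\omega_k}\\e^{2is\omega_k}&0\end{pmatrix}
\quad{\rm on}\ J_k .
\]
Write ${\cal N}(z)={\cal N}(\infty,z)$. Liouville's theorem gives $\det{\cal N}=1$ and
${\cal N}(z',z)={\cal N}(z')^{-1}{\cal N}(z)$. Away from the end-points ${\cal N}$ is
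bounded uniformly in $s$.

At $\alpha=\pm\frac12$ the diagonal entry of the jump in (\ref{RH}) vanishes, and
Liouville's theorem gives $S={\cal N}e^{-isg\sigma_3}$ for every $s>0$. Let
$v=(\varrho z^{-2}+\cdots)dz$ at infinity. Shrinking a large circle onto $J$ gives
\[
2\pi i\varrho_j=\oint gv_j=-\sum_k2\omega_k\int_{J_k}v_{j,+}
=\omega_{j+1}-\omega_j=\pi\Omega_j .
\]
The diagonal entries of $S_1$ are
$\pm(isG+\varrho\cdot\nabla\log\theta(s\Omega))$, so (\ref{ds}) becomes
$\partial_s\log\Delta=-2Gs+\Omega\cdot\nabla\log\theta(s\Omega)$. With (\ref{ends})
this yields the exact evaluation
\begin{equation}\label{exact}
\Delta(\pm\tfrac12,s)=e^{-Gs^2}\,\frac{\theta(s\Omega)}{\theta(0)} .
\end{equation}

\subsection{Behaviour near the end-points}
For other $\alpha$ we need Bessel parametrices \cite{DIZ97,KMVV04}. Take a small fixed
disc about $a_n$ and there write
\[
\epsilon=\epsilon_n,\qquad\omega=\omega_{[n]},\qquad\nu=\epsilon\alpha,\qquad
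y=\epsilon(g-\omega),\qquad t=sy .
\]
Then $y^2$ is a conformal coordinate, $y>0$ on $\Sigma$, and
$y_+=e^{\pi i\epsilon}y_-$ on $J$. With $\rK_\alpha$ the modified Bessel function, let
$\Phi(t)$ have first row
$\sqrt{2/\pi}\,(\rK_\alpha(i\epsilon t),-\rK_\alpha(-i\epsilon t))$, and let its second
row be $t\,d/dt$ of the first. The relation
$\rK_\alpha(e^{\pi i}x)+\rK_\alpha(e^{-\pi i}x)=2\cos\pi\alpha\,\rK_\alpha(x)$ shows that
$\Phi$ has the jump (\ref{RH}). For large $t$ with $|\arg t|\le\pi/2$,
\[
\Phi=t^{-\sigma_3/2}C\,(1+O(1/t))\,e^{-i\epsilon t\sigma_3},\qquad
C=\begin{pmatrix}1&-1\\-i\epsilon&-i\epsilon\end{pmatrix}e^{-\pi i\epsilon\sigma_3/4}.
\]
The matrix
\begin{equation}\label{W}
W={\cal N}e^{-is\omega\sigma_3}C^{-1}y^{\sigma_3/2}
\end{equation}
has no jump and is $O(|z-a_n|^{-1/2})$. It is therefore analytic in the disc, and
bounded there uniformly in $s$. Its determinant is $i\epsilon/2$.

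Define $R$ by
\begin{equation}\label{R}
S=RWs^{\sigma_3/2}\Phi\ \ \hbox{in the discs},\qquad
S=R\,{\cal N}e^{-isg\sigma_3}\ \ \hbox{elsewhere}.
\end{equation}
Its singularities at the $a_n$ are removable. Its jump is $1+O(1/s)$ on the circles.
On the part of $J$ outside the discs the jump is exponentially close to $1$, since
${\rm Im}\,g_+>0$ there. The small norm theory for analytic jumps \cite{DKMVZ} gives
\begin{equation}\label{small}
R=1+O\big(s^{-1}(1+|z|)^{-1}\big),\qquad
R'(x)=O\big(s^{-1}(1+|x|)^{-2}\big)\quad(x\in\Sigma),
\end{equation}
uniformly in $\alpha$.

By (\ref{S}), the vector $\psi=e^{\pi i\alpha\sigma_3/2}\gamma^{2\alpha}\phi$ equals
$S\,(e^{\pi i\alpha/2},e^{-\pi i\alpha/2})^t$. The Bessel function satisfies
$\pi i\rJ_\nu(t)=e^{-\pi i\nu/2}\rK_\nu(-it)-e^{\pi i\nu/2}\rK_\nu(it)$, so in the disc
\begin{equation}\label{loc}
\psi=-i\epsilon\sqrt{2\pi}\,RWs^{\sigma_3/2}\big(\rJ_\nu(t),\,t\rJ_\nu'(t)\big)^t .
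\end{equation}
We shall also need the positive numbers $\lambda_n$ given by
\begin{equation}\label{lam}
\lambda_n^2=\lim_{z\to a_n}y\gamma^{-2\epsilon_n}
=2|q(a_n)|\prod_{\substack{l\ne n\\ l-n\ {\rm even}}}|a_n-a_l|^{-1},\qquad
\prod_n\lambda_n^2=4^mQ .
\end{equation}

\subsection{Large gap asymptotics}
According to (\ref{CD}) and (\ref{var}), $\partial_\alpha\log\Delta$ is the integral of
$4\log\gamma$ against $\rho=\det(\psi,\psi')/2\pi i$ over $\Sigma$. We compare $\rho$
with
\[
\bar\rho=\frac s\pi g'+\frac1{\pi i}({\cal N}^{-1}{\cal N}')_{22}
=\frac s\pi g'+\frac1{\pi i}u'\cdot\nabla\log\theta(s\Omega),
\]
the second form coming from (\ref{N}). This function is analytic off $\bar J$, changes
sign across $J$, and equals $s/\pi+O(z^{-2})$ at infinity. Hence
$\int_J\bar\rho_+dx=0$. Apply Cauchy's theorem to $\bar\rho\log\gamma$ in each half
plane and add. The two large semicircles cancel, leaving
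\[
2\pv\int_\Sigma\bar\rho\log\gamma\,dx=-\frac{\pi i}2\int_J\bar\rho_+\,dx=0 .
\]
So only $\rho-\bar\rho$ contributes.

Outside the discs, (\ref{R}) and (\ref{small}) show that $\rho-\bar\rho$ is a sum of
constant multiples of $({\cal N}^{-1}{\cal N}')_{12}e^{2isg}$ and
$({\cal N}^{-1}{\cal N}')_{21}e^{-2isg}$, with error $O(s^{-1}(1+|x|)^{-2})$.
Integration by parts shows that this region contributes $O(1/s)$.

In a disc put $H=W^{-1}W'$, which is traceless. From (\ref{W}),
$({\cal N}^{-1}{\cal N}')_{22}=\frac12i\epsilon(yH_{12}-y^{-1}H_{21})$. Substituting
(\ref{loc}) then gives
\begin{multline}\label{diff}
\rho-\bar\rho=sg'\Big(b_\nu(t)-\frac1\pi\Big)\\
-\frac\epsilon2\Big\{\frac{H_{21}}y\Big(t\rJ_\nu^2-\frac1\pi\Big)
+2H_{22}\,t\rJ_\nu\rJ_\nu'-yH_{12}\Big(t\rJ_\nu'^2-\frac1\pi\Big)\Big\}
+O\Big(\frac1{sy}\Big),
\end{multline}
where $b_\nu(t)=\frac12\big((t-\nu^2/t)\rJ_\nu^2+t\rJ_\nu'^2\big)$. For
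$|\nu|\le\frac12$ the function $b_\nu$ is bounded, and
\begin{equation}\label{bas}
b_\nu(t)=\frac1\pi-\frac{\cos(2t-\pi\nu)}{2\pi t}+O(t^{-2}),\qquad t\to\infty .
\end{equation}

Take $y$ as the variable of integration, so that $|dx|=O(y)\,dy$. The expression in
braces is $O(1/y)$, so its contribution from $t\le1$ is $O(s^{-1}\log s)$. For $t\ge1$
each of its three Bessel factors has the form
$\pi^{-1}\cos(2t+{\rm const})+O(1/t)$. Integrating the cosines by parts, we find that
the second line of (\ref{diff}) contributes $O(s^{-1}\log^2s)$ in total.

In the first line $sg'|dx|=|dt|$, and by (\ref{lam})
\[
4\epsilon\log\gamma=2\log t-2\log(s\lambda_n^2)+O(y^2),
\]
with a remainder analytic in $y^2$. By (\ref{bas}), dropping this remainder and
extending the integral to $t=\infty$ costs $O(s^{-1}\log s)$. Put
$f_j(\nu)=2\int_0^\infty(\log t)^j(b_\nu(t)-1/\pi)\,dt$. We have shown that, uniformly
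in $\alpha$,
\begin{equation}\label{da}
\partial_\alpha\log\Delta=\sum_{n=1}^{2m}\epsilon_n
\big\{f_1(\epsilon_n\alpha)-f_0(\epsilon_n\alpha)\log(s\lambda_n^2)\big\}
+O(s^{-1}\log^2s).
\end{equation}

Multiply (\ref{da}) by $\sgn\alpha$ and integrate over $[-\frac12,\frac12]$. On the
left we get $\log\Delta(\frac12,s)+\log\Delta(-\frac12,s)-2\log E_2$. On the right, the
substitution $\alpha\mapsto\epsilon_n\alpha$ removes the dependence on $\epsilon_n$.
Using (\ref{exact}) and (\ref{lam}),
\[
\log E_2(J;s)=-Gs^2+\log\frac{\theta(s\Omega)}{\theta(0)}
+k_0\log(s^{2m}Q)+mk_1+O(s^{-1}\log^2s),
\]
where $k_0$ and $k_1$ depend on neither $m$ nor $J$. For $J=(-1,1)$ we have
$G=\frac12$ and $Q=1$, so (\ref{one}) forces $k_0=-\frac18$ and $k_1=\log C_2$. Hence
\begin{equation}\label{E2}
E_2(J;s)=C_2^m\,s^{-m/4}Q^{-1/8}e^{-Gs^2}\,\frac{\theta(s\Omega)}{\theta(0)}
\big(1+O(s^{-1}\log^2s)\big),
\end{equation}
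which is (\ref{main}) for $\beta=2$. From now on $\alpha=0$.

\section{Orthogonal matrix ensembles}
\subsection{Finite $N$ ensembles}
Tracy and Widom \cite{TW96} showed that $E_1^2/E_2$ and $E_4^2/E_2$ are finite
determinants. We derive versions of their formulas suited to large gaps.

Let $N$ be even, and let ${\cal H}$ be spanned by $e^{2\pi ikx/L}$,
$k=\pm\frac12,\dots,\pm\frac{N-1}2$. Its elements are antiperiodic, and
differentiation is invertible on it. At finite $N$ we take $\Sigma$ to be the
complement of $J$ in $(-L/2,L/2)$ and $K$ to be the projection onto ${\cal H}$. We put
$A=K\chi_\Sigma K$ on ${\cal H}$, and let $\cK$ be the kernel of $A^{-1}K$. Then
$E_2^{(N)}=\det A$, and
\begin{equation}\label{rep}
\int_\Sigma f(x)\cK(x,x')\,dx=f(x'),\qquad f\in{\cal H}.
\end{equation}
Let $F_n\in{\cal H}$ be the primitive of $\cK(\cdot,a_n)$. Define $2m\times2m$ matrices
$T,D$ and $m\times2m$ matrices $\Lambda,\Pi$ by
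\[
T_{ln}=\delta_{l,n}+\epsilon_nF_n(a_l),\qquad D={\rm diag}(\epsilon_n),\qquad
\Lambda_{kl}=\tfrac12\epsilon_l\sgn(a_l-c_k),\qquad \Pi_{kl}=\delta_{k,[l]} .
\]
Note that $\Lambda\Pi^t=1$. Integrating $(F_nF_{n'})'$ over $\Sigma$ and using
(\ref{rep}) gives
\[
F_n(a_{n'})+F_{n'}(a_n)=-\sum_l\epsilon_lF_n(a_l)F_{n'}(a_l).
\]
This says that $T^tDT=D$, so $T\in{\rm O}(m,m)$. Since $F_n(L/2)+F_n(-L/2)=0$, we also
have
\begin{equation}\label{LT}
(\Lambda T)_{kn}=\frac{\epsilon_n}2\Big(\sgn(a_n-c_k)
-\int_\Sigma\sgn(x-c_k)\,\cK(x,a_n)\,dx\Big).
\end{equation}

For $\beta=1$ and ordered points, (\ref{pdf}) is a constant times $\det[f_j(x_k)]$,
where $\{f_j\}$ is a basis of ${\cal H}$. By de Bruijn's formula \cite{dB55},
$(E_1^{(N)})^2$ is the determinant of the following bilinear form in
$f,F\in{\cal H}$, divided by its value for empty $J$:
\[
\frac12\int_\Sigma\!\int_\Sigma f(x)\sgn(x-x')F'(x')\,dx'dx
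=\int_\Sigma f(x)\Big(F(x)-\frac12\sum_k\sgn(x-c_k)\big(F(a_{2k})-F(a_{2k-1})\big)\Big)dx.
\]
This is a perturbation of rank $m$ of the form belonging to $A$. The ratio is
therefore $\det A$ times the determinant of the $m\times m$ matrix with entries
\[
\delta_{j,k}-\frac12\int_\Sigma\sgn(x-c_k)\big(\cK(x,a_{2j})-\cK(x,a_{2j-1})\big)dx .
\]
Comparing with (\ref{LT}), we obtain $(E_1^{(N)})^2=E_2^{(N)}\det(\Lambda T\Pi^t)$.

\subsection{Bulk scaling limit}
With ${\cal I}(x)=\int_0^xK(x',0)\,dx'$, the resolvent equation gives
\[
F_n(x)={\cal I}(x-a_n)+\int_J{\cal I}(x-x')\,\cK(x',a_n)\,dx' .
\]
As $N\to\infty$ the kernel $K$ tends to the sine kernel uniformly on compact sets.
Hence $\cK$, $F_n$ and $T$ converge, and we keep the same symbols for their limits.
Since $F_n(+\infty)+F_n(-\infty)=0$, formula (\ref{LT}) remains valid with an improper
integral. Thus
\begin{equation}\label{E1}
E_1(J;s)^2=E_2(J;s)\,\det(\Lambda T\Pi^t).
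\end{equation}

The matrix $T$ satisfies a linear system whose coefficients are given by the solution
of the equations of \cite{JMMS80}. Indeed
$\partial\cK(x,x')/\partial a_l=\epsilon_l\cK(x,a_l)\cK(a_l,x')$, which gives
$\partial T_{n'n}/\partial a_l=T_{n'l}\,\epsilon_n\cK(a_l,a_n)$ for $l\ne n$. As $T$ is
invariant under translation of $J$,
\begin{equation}\label{lin}
dT=T\,\big[\epsilon_n\cK(a_l,a_n)\,d(a_l-a_n)\big]_{l,n=1}^{2m}.
\end{equation}
For $m=1$ it follows that $T$ has eigenvectors $(1,\pm1)^t$ with eigenvalues
$e^{\mp\vartheta}$, where $d\vartheta=\cK(a_1,a_2)\,d(a_2-a_1)$. Then (\ref{E1}) is
the first formula of (\ref{FW}), with $\tau^\pm=E_2^{1/2}e^{\mp\vartheta/2}$.

The right side of (\ref{LT}) is exponentially small in $s$, through a cancellation
which a contour integral makes visible. Let ${\cal C}_k$ be the curve
$g^{-1}(\omega_k+i[h_k,\infty))$ together with its mirror image, oriented upwards. It
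meets the real axis only at $c_k$. Consider
\[
\frac{\det(\phi(a_n),\eta(z))}{2\pi i(z-a_n)} .
\]
This function is analytic off $\Sigma$, and its jump on $\Sigma$ is $\cK(x,a_n)$. It is
$O(e^{-s|{\rm Im}\,z|}/|z|)$ at infinity. Since $\det Y=1$, its singularities at the
end-points are logarithmic, apart from a term $1/2\pi i(z-a_n)$. Fold ${\cal C}_k$ onto
the real axis, once to the right and once to the left, using Jordan's lemma, and
average the two results. Comparison with (\ref{LT}) gives
\begin{equation}\label{cont}
(\Lambda T)_{kn}=-\epsilon_n\int_{{\cal C}_k}
\frac{\det(\phi(a_n),\eta(z))}{2\pi i(z-a_n)}\,dz .
\end{equation}

\subsection{Large gap asymptotics}
Let ${\cal N}^{(1)},{\cal N}^{(2)}$ be the columns of ${\cal N}$. By (\ref{loc}) and
(\ref{W}),
\[
\phi(a_n)=\sqrt{\pi s/2}\,\big({\bf w}_n+O(1/s)\big),\qquad
{\bf w}_n=\lim_{z'\to a_n}y^{1/2}{\cal N}(z')\,
e^{-i(s\omega_{[n]}+\pi\epsilon_n/4)\sigma_3}(1,1)^t .
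\]
From (\ref{N}), (\ref{half}) and (\ref{lam}) we find
\begin{equation}\label{dets}
\begin{split}
\det({\bf w}_n,{\cal N}^{(2)}(z))&=\lambda_n\big(e^{-\pi i/4}\gamma(z)\big)^{\epsilon_n}
e^{-is\omega_{[n]}}\,\Theta(u(z)-u(a_n)),\\
\det({\bf w}_n,{\cal N}^{(1)}(z))&=-\lambda_n\big(e^{\pi i/4}\gamma(z)\big)^{\epsilon_n}
e^{is\omega_{[n]}}\,\Theta(u(a_n)-u(z)).
\end{split}
\end{equation}

We may suppose that the discs do not meet the curves ${\cal C}_k$. Then
$\eta=R{\cal N}^{(2)}e^{isg}$ on the upper half of ${\cal C}_k$, and
$\eta=-R{\cal N}^{(1)}e^{-isg}$ on the lower half. Apart from the factor $R$, these are
analytic continuations of each other through $J_k$. The curve ${\cal C}_k$ is the path
of steepest descent through the saddle point $c_k$, at which
\[
g_+=\omega_k+ih_k,\qquad g_+''=-i\mu_k,\qquad\mu_k=|q'(c_k)|\,|p(c_k)|^{-1/2}.
\]
Laplace's method applied to (\ref{cont}) therefore gives
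\begin{equation}\label{decay}
(\Lambda T)_{kn}=e^{-sh_k}\big(X_{kn}(s\Omega)+O(1/s)\big),
\end{equation}
where
\begin{equation}\label{X}
X_{kn}(\xi)=\frac{\epsilon_n\lambda_n|\gamma(c_k)|^{\epsilon_n}}{2\sqrt{\mu_k}\,(a_n-c_k)}\,
e^{\pi i(d_k-d_{[n]})\cdot\xi}\,\Theta_\xi(u(c_k)-u(a_n)).
\end{equation}

We require the maximal minors of $X$. Let $X_I$ consist of the distinct columns
$I=(n_1,\dots,n_m)$. Take (\ref{F1}) for the even indices and let $z'\to a_n$. This
shows that $\gamma(z)^{\epsilon_n}/\big((z-a_n)\theta(u(z)-u(a_n))\big)$ is a constant
multiple of $1/{\cal E}(z,a_n)$, with the prime form written in a local coordinate at
$a_n$. So (\ref{F2}) applies to $X_I$. Since $\sum_jd_{[n_j]}-\sum_kd_k=\delta_I$, it
gives
\begin{equation}\label{cI}
\det X_I(\xi)=\hat c_I\,e^{-\pi i\delta_I\cdot\xi}\,
\frac{\theta(\xi+U-\xi_I)}{\theta(\xi)},
\end{equation}
with $\hat c_I$ independent of $\xi$.

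To find $\hat c_I$ we set $\xi=\xi_I$, where the entries become elementary. Divide
(\ref{F1}) for $I$ by (\ref{F1}) for the even indices, and let $z'\to a_n$ with
$n\in I$. The result is
\[
e^{\pi i\delta_I\cdot(u(z)-u(a_n))}\,\Theta_{\xi_I}(u(z)-u(a_n))
=\frac{\gamma_I(z)}{\gamma(z)^{\epsilon_n}}
\lim_{z'\to a_n}\frac{\gamma(z')^{\epsilon_n}}{\gamma_I(z')} .
\]
Let $\varphi_k$ be the argument of $\gamma_{I,+}$ on $J_k$, and let
$p_I(z)=\prod_{n\in I}(z-a_n)$. Then for $n\in I$,
\[
X_{kn}(\xi_I)=e^{\pi i(d_k-d_{[n]})\cdot\xi_I-\pi i\delta_I\cdot(u(c_k)-u(a_n))
+i(\varphi_k-\varphi_{[n]})}\,
\frac{\epsilon_n}{\sqrt2\,(a_n-c_k)}
\Big|\frac{q(a_n)\,p_I(c_k)}{p_I'(a_n)\,q'(c_k)}\Big|^{1/2}.
\]
Cauchy's determinant is
\begin{equation}\label{Cau}
\det\Big[\frac1{a_{n_j}-c_k}\Big]=\prod_j\frac1{a_{n_j}-c_j}
\prod_{j<k}\frac{(a_{n_k}-a_{n_j})(c_k-c_j)}{(a_{n_k}-c_j)(c_k-a_{n_j})},
\end{equation}
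and its modulus is exactly cancelled by the square roots in $X_{kn}(\xi_I)$.
Substituting in (\ref{cI}), we obtain
\begin{equation}\label{minor}
\det X_I(\xi)=2^{-m/2}\varsigma_I\,e^{-\pi i\delta_I\cdot(\xi+U-\xi_I)}\,
\frac{\theta(\xi_I)\,\theta(\xi+U-\xi_I)}{\theta(U)\,\theta(\xi)},
\end{equation}
where
\[
\varsigma_I=\exp\Big(i\sum_j(\varphi_j-\varphi_{[n_j]})\Big)\,
\sgn\det\Big[\frac{\epsilon_{n_j}}{a_{n_j}-c_k}\Big].
\]

Now $\det(X\Pi^t)$ is the sum of the $2^m$ minors with $n_j\in\{2j-1,2j\}$. For these
$[n_j]=j$ and $\epsilon_{n_j}(a_{n_j}-c_j)>0$, and the cross ratios in (\ref{Cau}) are
positive. Hence $\varsigma_I=1$. By (\ref{half}), $\delta_I=0$, and $\xi_I$ runs twice
through $\frac12\mathbb Z^{m-1}/\mathbb Z^{m-1}$. The sum is evaluated by
\[
\sum_{\delta'\in\{0,1\}^{m-1}}\theta(\tfrac12\delta')\,\theta({\bf x}-\tfrac12\delta')
=2^{m-1}\theta({\bf x}|2B)^2 .
\]
To verify this, note that the sum over $\delta'$ forces the two summation vectors to
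agree modulo $2$, and pass to their half sum and half difference. Consequently
\[
\det(X(\xi)\Pi^t)=2^{m/2}\,\frac{\theta(\xi+U|2B)^2}{\theta(U)\,\theta(\xi)} .
\]
For real $\xi$ this is bounded away from zero, and $X(\xi)$ is bounded. So (\ref{E1})
and (\ref{decay}) give
\begin{equation}\label{R1}
\frac{E_1(J;s)^2}{E_2(J;s)}=2^{m/2}e^{-hs}\,
\frac{\theta(s\Omega+U|2B)^2}{\theta(U)\,\theta(s\Omega)}\big(1+O(1/s)\big).
\end{equation}
Inserting (\ref{E2}), and noting that $C_1=2^{1/4}C_2^{1/2}$, proves (\ref{main}) for
$\beta=1$.

\section{Symplectic matrix ensembles}
\subsection{Finite $N$ ensembles and the bulk limit}
Keep the notation of Section 3.1, and take $\beta=4$ with $N/2$ points. Then
(\ref{pdf}) is a constant times $\det[f_j(x_k),f_j'(x_k)]$. By de Bruijn's second
formula \cite{dB55}, $(E_4^{(N/2)})^2$ is the determinant of the form
\[
\frac12\int_\Sigma(fF'-f'F)\,dx=\int_\Sigma fF'\,dx+\frac12\sum_n\epsilon_nf(a_n)F(a_n),
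\]
divided by its value for empty $J$. As a form in $f$ and $F'$, this is a perturbation
of rank $2m$ of the form belonging to $A$. The ratio is therefore
$\det A\,\det[\delta_{l,n}+\frac12\epsilon_nF_n(a_l)]$. In the bulk limit,
\begin{equation}\label{E4}
E_4(J;s/2)^2=E_2(J;s)\,\det\frac{1+T}2 .
\end{equation}

By continuity $\det T=1$, so the eigenvalues of $T$ can be listed as
$e^{\pm\vartheta_1},\dots,e^{\pm\vartheta_m}$. With a suitable choice of the
logarithms, (\ref{E4}) says that $E_4(J;s/2)$ is the mean of the $2^m$ functions
$E_2^{1/2}e^{(\pm\vartheta_1\pm\dots\pm\vartheta_m)/2}$. These fall into pairs with
product $E_2$. This completes the extension of (\ref{FW}) to several intervals.

\subsection{Large gap asymptotics}
Put $P_{kn}=\int_{J_k}\cK(x,a_n)\,dx$, so that $\Pi DT=(\Pi+P)D$. On $J_k$, outside the
discs,
\[
\phi=R_+\big({\cal N}_+^{(1)}e^{-isg_+}+{\cal N}_+^{(2)}e^{isg_+}\big).
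\]
The first term dominates, and $|e^{-isg_+}|$ has its unique maximum at $c_k$. If the
discs are small enough, the maximum principle shows that they contribute exponentially
less than $e^{sh_k}$. Laplace's method, with (\ref{CD}), the second formula of
(\ref{dets}) and $\Theta_\xi(-{\bf x})=\Theta_{-\xi}({\bf x})$, gives
\begin{equation}\label{grow}
P_{kn}=e^{sh_k}\big(X_{kn}(-s\Omega)+O(1/s)\big).
\end{equation}
Thus the growing rows of $T$ are governed by the same matrix $X$ as the decaying ones.

Let $V$ be the $2m\times m$ matrix whose non-zero entries are $V_{2j,j}=1$ for all
$j$, $V_{2j+1,j}=-1$ for $j<m$, and $V_{1,m}=1$. Then $\Lambda DV=0$ and
$\det(\Pi V)=2$. Therefore
\[
\det\Big\{\begin{pmatrix}\Lambda\\ \Pi D\end{pmatrix}\big(\Pi^t,\ DV\big)\Big\}=2,
\]
while
\[
\begin{pmatrix}\Lambda\\ \Pi D\end{pmatrix}(1+T)\big(\Pi^t,\ DV\big)
=\begin{pmatrix}1+\Lambda T\Pi^t&\Lambda TDV\\(2\Pi+P)D\Pi^t&(2\Pi+P)V\end{pmatrix}.
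\]
Extract $e^{sh_k}$ from row $k$ of the lower blocks. By (\ref{decay}) and
(\ref{grow}),
\begin{equation}\label{red}
\det\frac{1+T}2=2^{-2m-1}e^{hs}\big(\det(X(-s\Omega)V)+O(1/s)\big).
\end{equation}

The determinant $\det(XV)$ is a signed sum of the $2^m$ minors with
$n_j\in\{2j,2j+1\}$, where $2m+1$ is read as $1$. The sign has one factor $-1$ for each
$j<m$ with $n_j=2j+1$. For such $I$, exactly one of the two end-points separating
consecutive gaps belongs to $I$, so all the $\varphi_k$ are equal. The cross ratios in
(\ref{Cau}) are again positive, including when $n_m=1$. The factor
$\epsilon_{n_j}(a_{n_j}-c_j)$ is negative exactly when $j<m$ and $n_j=2j+1$. Hence
$\varsigma_I$ cancels the sign of each term.

By (\ref{half}) we now have $\xi_I=\frac12B\delta_I$, and $\delta_I$ runs twice through
$\mathbb Z^{m-1}/2\mathbb Z^{m-1}$. With ${\bf x}=\xi+U$, the $I$-dependent factor in
(\ref{minor}) is
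\[
e^{-\pi i\delta_I\cdot({\bf x}-\xi_I)}\theta(\xi_I)\,\theta({\bf x}-\xi_I)
=\sum_{{\bf k},{\bf l}\in\mathbb Z^{m-1}+\delta_I/2}
e^{\pi i({\bf k}\cdot B{\bf k}+{\bf l}\cdot B{\bf l})+2\pi i{\bf k}\cdot{\bf x}} .
\]
Sum over the classes of $\delta_I$ and use the integer vectors ${\bf k}\pm{\bf l}$ as
summation variables. The result is $\theta(\frac12{\bf x}|\frac12B)^2$, so
\[
\det(X(\xi)V)=2^{1-m/2}\,
\frac{\theta(\frac12(\xi+U)|\frac12B)^2}{\theta(U)\,\theta(\xi)} .
\]
This too is bounded away from zero for real $\xi$. From (\ref{E4}) and (\ref{red}),
\begin{equation}\label{R4}
\frac{E_4(J;s/2)^2}{E_2(J;s)}=2^{-5m/2}e^{hs}\,
\frac{\theta(\frac12(s\Omega-U)|\frac12B)^2}{\theta(U)\,\theta(s\Omega)}
\big(1+O(1/s)\big).
\end{equation}
Replace $s$ by $2s$ and insert (\ref{E2}). Since $C_4=2^{-5/4-1/8}C_2^{1/2}$, this
proves (\ref{main}) for $\beta=4$.

The three cases are collected in the table below. The right side of (\ref{main})
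makes sense for every $\beta>0$, and for $m=1$ it has the form proved by Valk\'o and
Vir\'ag \cite{VV10}. We conjecture that it holds for all $m$ and $\beta$, with
$C_\beta$ the one-interval constant, but our proof covers only $\beta=1,2,4$.

\begin{center}
\renewcommand{\arraystretch}{1.7}
\begin{tabular}{|c|c|c|c|}\hline
&Orthogonal&Unitary&Symplectic\\ \hline
Probability&$E_1(J;s)$&$E_2(J;s)$&$E_4(J;s/2)$\\ \hline
Exact form&$\big(\tau\det\Lambda T\Pi^t\big)^{1/2}$&$\tau$&
$\big(\tau\det\frac12(1+T)\big)^{1/2}$\\ \hline
Decay&$s^{-m/8}e^{-Gs^2/2-hs/2}$&$s^{-m/4}e^{-Gs^2}$&$s^{-m/8}e^{-Gs^2/2+hs/2}$\\ \hline
Oscillation&$\theta(s\Omega+U|2B)$&$\theta(s\Omega|B)$&
$\theta(\frac12(s\Omega-U)|\frac12B)$\\ \hline
\end{tabular}
\end{center}

\end{document}
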